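\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CW}{\mathcal W}
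\newcommand{\CF}{\mathcal F}
\newcommand{\der}{\mathrm{der}}

\title[Places of proximity and Zilber--Pink]{Places of proximity and the Zilber--Pink conjecture for Shimura threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for every Shimura variety of dimension three. In Shimura varieties of abelian type of any higher dimension, apart from one family of unitary groups, we show that a Hodge generic curve over $\Qb$ has only finitely many points on special curves. We also treat special subvarieties with simple group and less than half the ambient dimension. No degeneration is assumed, and the special subvarieties need not be defined by endomorphisms. The main step is a height bound, obtained from the equidistribution of places of proximity in torsion covers.
\end{abstract}

\maketitle

\section{Introduction}

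Let $S$ be a connected Shimura variety with adjoint group $G$, and let $C\subset S$ be an irreducible curve that is Hodge generic, meaning that no proper special subvariety contains it. The Zilber--Pink conjecture predicts that only finitely many points of $C$ lie on special subvarieties of codimension at least two. For special points this is part of the Andr\'e--Oort conjecture, now a theorem \cite{Tsi18,PST21}. We treat the next case, that of special curves. When $S$ is a threefold, this is all that remains of the conjecture.

\begin{theorem}\label{thm:threefolds}
The Zilber--Pink conjecture holds for every Shimura variety of dimension three.
\end{theorem}

This follows from a result in arbitrary dimension. We say that $S$ is of abelian type if its adjoint datum is.

\begin{theorem}\label{thm:curves}
Let $S$ be of abelian type with $\dim S\geq3$. Assume that no $\Q$-simple factor of $G$ has both $\mathrm{PU}(3,1)$ and $\mathrm{PU}(2,2)$ among its real factors. Let $C\subset S$ be a Hodge generic curve defined over $\Qb$. Then only finitely many points of $C$ lie on special curves.
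\end{theorem}

The assumption on $G$ holds whenever $\dim S\leq6$, and for $\mathcal A_g$ for every $g$.

Habegger and Pila \cite{HP12} obtained the first cases of the conjecture for curves in $Y(1)^n$ by combining point counting with a height bound. Daw and Orr \cite{DO21,DO25} derived such bounds from Andr\'e's G-functions method \cite{And89}, for curves with a suitable degeneration. Without a degeneration one must center the method at an interior point, following Beukers \cite{Beu93} and Andr\'e \cite{And95}. This was developed in \cite{DOP25,Pap25}, where the bounds depend on the number of supersingular places of proximity. The class number problem that motivates \cite{Pap25} has since been addressed by other means \cite{OAI26b}; we make no use of that work.

Supersingular places were overcome in 2026 for two threefolds: $\mathcal A_2$, by OpenAI \cite{OAI26a}, and $Y(1)^3$, by Papas \cite{Pap26}. We know of no other threefold for which a complete proof has appeared. We borrow from these works, as presented in \cite{Pap26}, the idea of pairing a point with its conjugate under a local Frobenius, and of showing that the pair either satisfies a non-trivial relation or lies on one of a bounded set of correspondences.

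The relations in \cite{Pap26} come from integral traces of isogenies. For a general special subvariety there are no such isogenies. We therefore replace the solutions of the Gauss--Manin connection by the algebraic functions on the torsion covers of $C$, and the period relations by relations modulo auxiliary primes. Besides removing the need for endomorphisms, this gives \emph{lower} bounds for the contribution of sets of places. We use these to find a place of proximity at which Frobenius is forced to act trivially on a group on which it cannot.

\subsection{Height bounds and applications}
Write $\fg=\Lie G$. For $s\in S(\CC)$, let $H_s\subset G$ be its Mumford--Tate group and $\fh_s=\Lie H_s$. Orthogonal complements in $\fg$ are taken for the Killing form.

\begin{definition}
A reductive subgroup $H\subset G$, or its Lie algebra $\fh$, is \textbf{small} if some element of $\fh_\CC^\perp$ commutes with no non-zero element of $\fh_\CC$.
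\end{definition}

Reductive subgroups of small groups are small. Our main technical result is the following.

\begin{theorem}\label{thm:height}
Let $S$ be of abelian type, and let $C\subset S$ be a curve over a number field $K$, contained in no proper weakly special subvariety. Let $h$ be a Weil height on $C$. There are $c_1,c_2>0$ such that
$$h(s)\leq c_1[K(s):K]^{c_2}$$
for every $s\in C(\Qb)$ for which $H_s$ is small.
\end{theorem}

\begin{theorem}\label{thm:small}
Let $S$ and $C$ be as in Theorem~\ref{thm:height}. Only finitely many points of $C$ lie on special subvarieties of codimension at least two whose generic Mumford--Tate group has small image in some non-trivial quotient of $G$.

In particular, only finitely many points of $C$ lie on special subvarieties $Z$ with $\Q$-simple semisimple generic Mumford--Tate group and $\dim Z<\frac12\dim S$.
\end{theorem}

We do not prove the conjecture for all curves. The group attached to two disjoint isogeny relations in $Y(1)^4$ is not small, and our method says nothing about that case. Our constants are ineffective.

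\subsection{Outline of the height bound}
Suppose that $s$ has small group and height much larger than any fixed power of its degree. We choose a center $s_0$ with a group of the same kind. At a place $w$ of proximity, transport from $s$ to $s_0$ gives a second subalgebra $\theta_w\fh_s$ of the $\ell$-adic Lie algebra at $s_0$. If places are weighted by their contribution to $h(s)$, then the $\theta_w$ equidistribute in the monodromy group at every moderate level.

\subsubsection{Conjugate points}
The relative position of $\fh_{s_0}$ and $\theta_w\fh_s$ is Galois invariant. Together with equidistribution, this shows that the places above any one place of $\Q$ carry little weight. It also shows that, for $\sigma$ a Frobenius element at a typical $w$, the pair $(s,\sigma s)$ lies on a correspondence that identifies the two adjoint variations. We obtain a twisted Frobenius normalizing both $\fh_{s_0}$ and $\theta_w\fh_s$.

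\subsubsection{A forbidden residue class}
Smallness provides a residue class for $\theta_w$ in which this twisted Frobenius must act trivially on $\fh_{s_0}^{\der}$. That is incompatible with the weak admissibility of crystalline cohomology. But by equidistribution the class does occur.

\subsection{Notation}
For $s\in C(\Qb)$ we write $d=\max(2,[K(s):K])$ and $h=\max(3,h(s))$. The letter $c$ and implied constants denote positive quantities independent of $s$. We give the set of places $w$ of $\Qb$ its usual measure, so that $h(\alpha)=\int\log^+|\alpha|_w$. We write $\CC_w$ for the completion of $\Qb$ at $w$, and $G_L$ for the absolute Galois group of $L$.

\section{Mumford--Tate algebras of the fibers}\label{sec:mt}

Our statements are unaffected by finite covers of $S$ and $C$, and by removing finitely many points of $C$. We may thus assume that $S$ is of Hodge type. We use the symplectic representation $V$ constructed in \cite[2.3.7--2.3.10]{Del79}. As a $\fg_\CC$-module, it is a sum of fundamental representations of the simple ideals, and every simple ideal occurs. In types $A$ and $C$ the standard representation occurs. For a $\Q$-factor of type $A_3$ with no real factor $\mathrm{PU}(2,2)$, its exterior square occurs too.

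We obtain a polarized abelian scheme $A\to C$, with $C$ smooth, affine and geometrically connected over a Galois number field $K$. We assume that $A[3]$ is constant and that the monodromy group $\Pi$ has connected Zariski closure. We view $\fg$ as a subvariation of $\End H_1(A_s,\Q)$, with its induced lattice, and write $\fg_s$ and $\fg_{s,\ell}$ for its Betti and $\ell$-adic fibers.

By \cite{Del82}, each $\sigma\in G_\Q$ carries $\fh_{s,\ell}\subset\fg_{s,\ell}$ to the corresponding algebras of the fiber at $\sigma s$ of $\sigma A\to\sigma C$. Thanks to the level structure, $G_{K(s)}$ fixes all Hodge classes on powers of $A_s$, so it acts through the Mumford--Tate group.

For $C$ Hodge generic, $G=G_1\times G_2$, where $G_2$ is the Zariski closure of the image of $\Pi$ and $C$ has constant image in the Shimura variety of $G_1$. The curve lies in no proper weakly special subvariety exactly when $G_1=1$; see \cite{And92,Moo98}. In that case we say that $C$ has \emph{dense monodromy}.

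We also recall that the pairs consisting of a Mumford--Tate subgroup and its Hodge cocharacter form finitely many conjugacy classes over $\CC$. Indeed, this holds for semisimple subgroups, and a maximal torus of a Mumford--Tate group is generated by conjugates of the Hodge cocharacter.

\subsection{Heights of Mumford--Tate algebras}
Cover $C(\CC)$ by finitely many simply connected semialgebraic charts, which are sectors near the punctures. Flat trivializations on them identify $\fg_s$ with $\fg$. Let $P_s\in\End(\fg)$ be the orthogonal projector onto $\fh_s$.

\begin{prop}\label{prop:disc}
The entries of $P_s$ have numerators and denominators $\ll(dh)^c$.
\end{prop}

The second step below is in the spirit of the use of $p$-adic invariant theory in \cite{RY25}.

\begin{proof}
Let $M$ be the Mumford--Tate group of $A_s$, let $g=\dim A_s$, and put $\fm=\Lie M\cap\End H_1(A_s,\Z)$. The $\Q$-span $\mathcal E$ of $M$ is the commutant of $\End^0(A_s)$. By \cite{Fal84}, there is an order $R\subset\mathcal E$ such that $R\otimes\Z_\ell$ is spanned by the image of $G_{K(s)}$ for every $\ell$. All discriminants refer to trace forms.

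\emph{Step 1: $|\disc R|\ll(dh)^c$.} Under left multiplication, $\mathcal E$ is a Hodge substructure of $H_1(A_s^{2g},\Q)$, and $R$ is a Galois-stable lattice in it. Thus $R=H_1(B,\Z)$ for an abelian variety $B/K(s)$ with $\End B=R^{\mathrm{op}}$, and $B\times B'$ is isogenous to $A_s^{2g}$ for some $B'$. By \cite[Th\'eor\`eme~1.4]{GR14}, the isogeny can be taken of degree $\ll(dh)^c$. By \cite{MW94}, $|\disc\End A_s|\ll(dh)^c$. Hence the same kind of bound holds for $\End(B\times B')$, and for its orthogonal direct summand $\End B$. The two trace forms on $R$ differ by bounded factors on the simple components, so the claim follows.

\emph{Step 2: $|\disc\fm|\ll|\disc R|^c$.} Let $r=\dim\mathcal E$. In the product of a Grassmannian with $\GL_{2g}^r$, let $Y$ be the Zariski closure of the set of tuples $(\Lie M',\gamma_1,\dots,\gamma_r)$, with $M'$ conjugate to $M_\CC$ and $\gamma_i\in M'$. Only finitely many varieties $Y$ occur, and they are defined over $\Q$. Put $\delta=\det(\tr\gamma_i\gamma_j)$.

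We claim that the trace form on $\fm_0$ is non-degenerate whenever $(\fm_0,\gamma_1,\dots,\gamma_r)\in Y$ and $\delta\ne0$. Write this point as the limit of an arc over $\CC[[t]]$, and let $M_0$ be the special fiber of the schematic closure of $M'$. This closure is a flat group scheme, hence smooth. So $\Lie M_0=\fm_0$ and $\gamma_i\in M_0$. The span of $M_0$ has dimension at most $r$, so it equals the span of the $\gamma_i$. It is a semisimple algebra because $\delta\neq0$. Thus $M_0$ is reductive, which proves the claim.

By the Nullstellensatz there are fixed integers $N,k\geq1$ such that, on each standard chart of the Grassmannian, $N\delta^k$ equals on $Y$ the product of the discriminant and a regular function with integer coefficients. For a prime $\ell$, the saturated lattice $\fm\otimes\Z_\ell$ is a $\Z_\ell$-point of one of these charts. Take for the $\gamma_i$ a basis of $R\otimes\Z_\ell$ consisting of Galois elements. Varying $\ell$ shows that $\disc\fm$ divides $N(\disc R)^k$.

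\emph{Step 3.} The space $\fm_\R$ is stable under the Hodge adjoint, so the Hodge covolume of $\fm$ is $|\disc\fm|^{1/2}$. Near a puncture with parameter $t$, the Hodge norm and a flat norm differ by at most a power of $\log|t|^{-1}$, and $\log|t(s)|^{-1}\ll dh$ by Liouville's inequality. By Minkowski's theorem, $\fm_\Q$ is spanned by integral vectors of flat norm $\ll(dh)^c$. Since $\fh_s$ is its image under a fixed linear map, Cramer's rule concludes the proof.
\end{proof}

\subsection{Twisted Frobenius elements}\label{sec:twisted}
Assume that $C$ has dense monodromy and $\dim S\ge2$, and fix $s_0\in C(K)$.

\begin{definition}
An isomorphism $\iota:\fg_{s_0}\to\fg_{\sigma s_0}$ is \textbf{admissible} if there is a smooth connected curve $\Gamma$, with dominant maps to $C$ and $\sigma C$ and a point above $(s_0,\sigma s_0)$, on which $\iota$ extends to an isomorphism of local systems of $\Q$-Lie algebras.
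\end{definition}

The graph of such an extension is the Lie algebra of the algebraic monodromy group of $A\times\sigma A$ over $\Gamma$. It is therefore a subvariation of Hodge structure, and $\iota$ is an isomorphism of Hodge structures at every point of $\Gamma$. The same description shows that Galois conjugation preserves admissibility, defined in the same way between any two conjugates of $s_0$. So does composition, by taking fiber products.

\begin{lemma}\label{lem:finite}
There are only finitely many admissible isomorphisms.
\end{lemma}

\begin{proof}
It suffices to treat automorphisms of $\fg_{s_0}$. Let $X$ be the Hermitian domain, $x_0\in X$ a lift of $s_0$, and $Y$ the irreducible component of the preimage of the closure of $C$ that contains the germ of the period image at $x_0$. An admissible automorphism acts on $X$, fixing $x_0$ and preserving $Y$. It is determined by this action, since $G$ has no compact $\Q$-factor.

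The stabilizer of $Y$ in $\Aut X$ is closed and contains the image of $\Pi$, so its Lie algebra is an ideal. If this ideal were non-zero, we would have $Y=X_1\times\{y\}$ in a decomposition $X=X_1\times X_2$ with $\dim X_2\geq1$. Then $\Pi$ would fix $y$, contrary to density. So the stabilizer is discrete, and its subgroup fixing $x_0$ is finite.
\end{proof}

Let $\CF_\ell$ be the set of automorphisms $\iota^{-1}\sigma$ of $\fg_{s_0,\ell}$, with $\sigma\in G_\Q$ and $\iota$ admissible. It is closed under multiplication, commutes with $P_{s_0}$, and lies in a bounded number of cosets of $H_{s_0}(\Q_\ell)$. For large $\ell$ it preserves the lattice.

A \emph{Frobenius element} at $w\mid p$ is an element of the decomposition group of $w$ in $G_\Q$ that acts as the $p$-th power on the residue field.

\begin{lemma}\label{lem:frob}
Suppose that $\fk:=\fh_{s_0}^{\der}\neq0$. For all but finitely many primes $p$ the following holds. If $\sigma$ is a Frobenius element at $w\mid p$, $\iota$ is admissible and $\ell\ne p$, then $\iota^{-1}\sigma$ acts non-trivially on $\fk_\ell$.
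\end{lemma}

\begin{proof}
Let $M$ be the Mumford--Tate group of $B=A_{s_0}\times\sigma A_{s_0}$. Since $\iota$ is a Hodge class, $\Lie M^{\der}$ is the graph of $\iota|_\fk$. We discard the finitely many $p$ that divide $6$, ramify in $K$, or at which one of the finitely many $B$ has bad reduction or $M$ has non-hyperspecial level.

Suppose that $\sigma=\iota$ on $\fk_\ell$. Then every power of $\sigma$ agrees on $\fk_\ell$ with an admissible isomorphism. By Lemma~\ref{lem:finite}, some power of the Frobenius of the reduction $\widetilde B$ is central in $M$.

Let $I$ be the $\Q$-group of geometric self-quasi-isogenies of $\widetilde B$ that fix the $\ell$-adic and crystalline realizations of the Hodge tensors. By \cite[Corollary~2.3.2]{Kis17}, $I_{\Q_\ell}$ is the centralizer in $M_{\Q_\ell}$ of a sufficiently divisible power of Frobenius, hence all of $M_{\Q_\ell}$. Comparing dimensions, $\mathfrak i=\Lie I^{\der}$ spans $\Lie M^{\der}$ in the crystalline realization as well.

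The reduction of $\sigma A_{s_0}$ is $\widetilde A_{s_0}^{(p)}$, and on Tate modules $\sigma$ specializes to the Frobenius isogeny $\mathrm{Fr}$. Our assumption thus gives $\xi_2\circ\mathrm{Fr}=\mathrm{Fr}\circ\xi_1$ for all $(\xi_1,\xi_2)\in\mathfrak i$. This is an identity of homomorphisms of abelian varieties, so it also holds in crystalline cohomology. Consequently, under the de Rham--crystalline comparison, conjugation by $\mathrm{Fr}$ agrees with $\iota_{dR}$ on $\fk_{dR}\otimes K_w$.

As $\iota_{dR}$ respects Hodge filtrations, $F^1\fk_{dR}\otimes K_w$ is stable under the crystalline Frobenius. It is non-zero because $H_{s_0}$ is not a torus. It has Hodge weight $1$, and slope $0$ since $\mathfrak i$ consists of endomorphisms. This contradicts the weak admissibility of $\End H^1_{dR}(A_{s_0}/K_w)$.
\end{proof}

\section{Background on places of proximity}

\subsection{Algebraic G-functions}
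We need a version of Weil's decomposition theorem, in the style of \cite{Bom83}, with polynomial constants and in two variables. The proof is Runge's method.

Let $\CX\subset\mathbb A^k$ be an irreducible curve over $\Qb$, with $k$ fixed, whose first coordinate $x$ has degree $\mu\geq1$. For $B\geq2$, call a function $z$ on $\CX$ \emph{$B$-bounded} if $h(z(Q))\le B(h(x(Q))+1)$ for all but finitely many $Q$. We say that $\CX$ has \emph{complexity at most $B$} if $\mu\le B$ and its coordinates are $B$-bounded. Assume this from now on.

A $B$-bounded function $z$ has degree at most $B\mu$. By B\'ezout's theorem, its minimal equation $\Phi(x,z)=0$ is determined by $B^c$ points at which $x$ is a root of unity. By Cramer's rule, $\Phi$ has height at most $B^c$. In particular, if $z\ne0$, its zeros and poles satisfy $h(x)\le B^c$. It also follows that the function field is generated over $\Qb(x)$ by a $B^c$-bounded polynomial $y$ in the coordinates that is integral over $\Qb[x]$.

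Let $b$ range over the zeros of $x$ on the smooth projective model, with multiplicities $e_b$, and write $x=t^{e_b}$ at $b$. The quantitative Eisenstein theorem \cite{BB13} gives numbers $\rho_w\geq1$, at least $2$ at archimedean places, with $\int\log\rho_w\le B^c$ and the following property. Each $y^j$ with $j<\mu$, each non-zero coordinate, and the inverse of each such coordinate has at $b$ an expansion $t^{-\nu}\sum_{i\geq0}a_it^i$, with $\nu\geq0$ its pole order and $|a_i|_w\le\rho_w^{i+1}$. We may enlarge the $\rho_w$ subject to a bound of the same form.

\begin{definition}
A point $Q\in\CX(\Qb)$ is \textbf{$w$-close} to $b$ if it is the value of the expansions at $b$ of the coordinates at some $\tau\in\CC_w$ with $0<|\tau|_w<\rho_w^{-2}$. The \textbf{weight} of a set of places $\CW$ is
$$\wt(\CW)=\int_{\CW}\log^+|1/x(Q)|_w.$$
\end{definition}

If $w$ is finite and $z$ is one of the above functions, regular at $b$, then on this disc
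\begin{equation}\label{eq:close}
|z(\tau)-z(b)|_w\le\rho_w^2|\tau|_w<1.
\end{equation}

\begin{prop}\label{prop:runge}
Let $0<\epsilon<\frac12$, and suppose that $\eta:=h(x(Q))>(B/\epsilon)^c$.
\begin{enumerate}
\item The places at which $Q$ is close to no $b$ have weight at most $B^c$.
\item The places at which $Q$ is close to a given $b$ have weight within $\epsilon\eta$ of $e_b\eta/\mu$.
\item Let $\CX'$, $x'$, $\mu'$, $Q'$ be a second set of such data, with $h(x'(Q'))=\eta$. Let $\mathcal B$ be a set of at most $\epsilon^2\mu\mu'$ pairs of simple zeros of $x$ and $x'$. Suppose that, on a set of places of weight greater than $3\epsilon\eta$, we have $|x(Q)|_w=|x'(Q')|_w$ and $(Q,Q')$ is close to a pair in $\mathcal B$. Then $R(x(Q),x'(Q'))=0$ for a non-zero polynomial $R$ of degree and height at most $(B/\epsilon)^c$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $|x(Q)|_w<\rho_w^{-2\mu}$, all the expansions converge at the relevant roots of $x(Q)$. Factor the characteristic polynomial over $\Qb(x)$ of a generic linear form in the coordinates using these expansions, and evaluate at $Q$. This shows that $Q$ is one of their values. The other places have weight at most $2\mu\int\log\rho_w$.

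(2) Let $L$ be an integer of size a large fixed power of $B/\epsilon$. Linear algebra gives a non-zero $f=\sum_{i\le L,\,j<\mu}q_{ij}x^iy^j$ vanishing to order $\mu L$ at $b$, whose coefficient vector $q$ has height at most $(BL)^c$. As $f$ is $(BL)^c$-bounded and $\eta$ is large, $f(Q)\neq0$. At every place,
$$\log|f(Q)|_w\le\log\|q\|_w+(BL)^c\log\rho_w+L\log^+|x(Q)|_w+\mu\log^+|y(Q)|_w.$$
On the set $\CW_b$ of places at which $Q$ is close to $b$, the expansion of $f$ gives instead
$$\log|f(Q)|_w\le\log\|q\|_w+(BL)^c\log\rho_w+\frac{\mu L}{e_b}\log|x(Q)|_w.$$
The product formula yields $\frac{\mu L}{e_b}\wt(\CW_b)\le(L+B^c)\eta+(BL)^c$, which is the upper bound. The lower bound follows from (1) and the upper bounds for the other zeros, applied with $\epsilon/2\mu$.

(3) Put $T=\lfloor L/\epsilon\rfloor$. Since $|\mathcal B|T^2\le\mu\mu'L^2$, there is a non-zero combination $f$ of the products $x^iy^jx'^{i'}y'^{j'}$, in the same ranges, that vanishes to total order $T$ at each pair in $\mathcal B$ and has height at most $(BL)^c$. If $f(Q,Q')\ne0$, the argument of (2) gives $3\epsilon\eta T\le(2L+B^c)\eta+(BL)^c$, which is false. So $f(Q,Q')=0$.

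Let $R$ be the norm of $f$ to $\Qb(x,x')$. It is a non-zero polynomial of degree at most $(BL)^c$. Its values at pairs of roots of unity have height at most $(BL)^c$, and interpolation bounds its height.
\end{proof}

\subsection{Torsion covers}\label{sec:covers}
Fix $s_0\in C(K)$, a closed affine embedding of $C$ whose first coordinate $x$ has a simple zero at $s_0$, and an embedding $A\subset\mathbb P^N\times C$. Choose the $\rho_w$ for $C$ so that the discs around distinct zeros are disjoint. On covers of $C$ we take them at least as large.

Call a finite place \emph{good} if it lies above none of a fixed finite set of primes, outside which these data and their conjugates have good reduction, $x$ is \'etale at $s_0$, and $\rho_w=1$. At a good place, $s\neq s_0$ is close to $s_0$ exactly when they have the same reduction.

Given $s$ and $n\geq2$, choose a basis $\tilde s$ of $A_s[n]$, and let $C_n$ be the component through $\tilde s$ of the \'etale cover of $C$ parametrizing bases. Its points above $s_0$ correspond bijectively to the isomorphisms $A_s[n]\to A_{s_0}[n]$ induced by parallel transport along paths in $C(\CC)$. We call these \emph{transports}.

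Choose a linear form with integer coefficients $\ll n^c$ that does not vanish on $A_s[n]\cup A_{s_0}[n]$, and use it to give affine coordinates to the basis vectors. Torsion points of $A_u$ have Weil height $\ll h(u)+1$ by \cite{Sil83}. So $C_n$ is birational to a curve of complexity $\ll n^c$, and Proposition~\ref{prop:runge} applies to it. We take the same $\rho_w$ for all components of the cover.

If $\tilde s$ is $w$-close to a point above $s_0$, let $\theta_w$ be the corresponding transport. Its inverse sends a point of $A_{s_0}[n]$ to the value at $s$ of the formal torsion section through it. It follows that
\begin{equation}\label{eq:equivariance}
\theta_{\sigma w}=\sigma\theta_w\sigma^{-1}
\end{equation}
whenever both sides are defined, the left side referring to $\sigma s$ and $\sigma s_0$.

At a good place $w\nmid n$, the group $A[n]$ is constant on the residue disc of $s_0$. So $\theta_w$ is the isomorphism given by the common reduction. In particular, for $w\nmid\ell$ we obtain an isomorphism $\theta_w$ of $\ell$-adic Tate modules, which is a limit of transports.

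\section{Relations at places of proximity}\label{sec:relations}

In this section we prove Theorem~\ref{thm:height} for the points at which $H_s$ is not a torus. The other points are covered by Proposition~\ref{prop:cm}.

\subsection{Notation}
Suppose that the bound fails. Then there is a sequence $\mathcal S$ of points with small non-commutative $H_s$, along which $h$ eventually exceeds every fixed power of $\Lambda:=d\log h$. In particular $\dim S\geq2$. A quantity is \emph{moderate} if it is $O(\Lambda^c)$. We freely pass to infinite subsequences, and a prime is \emph{large} if it exceeds a constant independent of $s$.

We may assume that all $P_s$ lie in one $G$-orbit $\CO\subset\End(\fg)$. This orbit is closed by the Kempf--Ness criterion, since $P_s$ is self-adjoint for the Hodge metric. We spread out $\CO$ and the other fixed objects below over a localization of $\Z$. Let $\Delta(s)$ be the denominator of $P_s$. By Proposition~\ref{prop:disc}, $\log\Delta(s)$ is moderate, and $P_s\in\CO(\Z_\ell)$ for large $\ell\nmid\Delta(s)$.

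Let $\widetilde G$ be the simply connected cover of $G$. By strong approximation \cite{Nor87}, for large $\ell$ the $\ell$-adic closure of $\Pi$ contains the image of $\widetilde G(\Z_\ell)$. The image $G(\F_\ell)^+$ of $\widetilde G(\F_\ell)$ has bounded index and trivial centralizer in $G(\F_\ell)$. It is a product of non-abelian simple groups generated by elements of order $\ell$.

\subsection{Choice of the center}

\begin{lemma}\label{lem:center}
After passing to a subsequence, there is a finite set $\mathcal S_0\subset\mathcal S$ with the following property. For each $s\in\mathcal S$ there are $s_0\in\mathcal S_0$ and a large moderate prime $\ell$ such that $P_s$ and $P_{s_0}$ lie in the same $\widetilde G(\Z_\ell)$-orbit in $\CO(\Z_\ell)$.
\end{lemma}

\begin{proof}
Write $\CO=\widetilde G/\widetilde N$ and $\Phi=\pi_0(\widetilde N)$. Over a number field $E$ that makes $\Phi$ constant, the fiber of $\widetilde G/\widetilde N^\circ\to\CO$ at $P_s$ gives a homomorphism $\chi_s:G_E\to\Phi$. By Lang's theorem and Hensel's lemma, for large $\ell\nmid\Delta(s)$ split in $E$, the orbit of $P_s$ is determined by the value of $\chi_s$ at a Frobenius element above $\ell$.

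Choose $E$ Galois and $\Phi_0\subset\Phi$ such that $\chi_s(G_E)=\Phi_0$ for infinitely many $s$, with $m=|\Phi_0|$ minimal, and keep only these $s$. By minimality, for each finite extension $E'/E$ we have $\chi_s(G_{E'})=\Phi_0$ for all but finitely many $s$. We can therefore choose $s_1,\dots,s_m$ successively so that $(\chi_{s_i})_i$ maps $G_E$ onto $\Phi_0^m$.

By Chebotarev's theorem, a fixed set of primes of positive density consists of primes split in $E$ with a Frobenius element at which the $\chi_{s_i}$ take all values in $\Phi_0$. It contains a large prime $\ell\ll1+\log\Delta(s)$ not dividing $\Delta(s)$. There $\chi_s$ agrees with some $\chi_{s_i}$.
\end{proof}

We may assume that the center $s_0$ is the same for all $s$, and enlarge $K$ so that it is rational. We adopt the notation of Sections~\ref{sec:twisted} and~\ref{sec:covers}, normalize $h=h(x(s))$, and write $H$, $\fh$, $P_0$ for $H_{s_0}$, $\fh_{s_0}$, $P_{s_0}$. Recall that $\fk=\fh^{\der}\ne0$.

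\subsection{A forbidden residue class}

\begin{prop}\label{prop:class}
There is an integer $k$ such that, for every large $\ell$, there is a residue class $\Omega\subset\CO(\Z_\ell)$ modulo $\ell^k$, reducing to $P_0$ modulo $\ell$, with the following property. Every $F\in\CF_\ell$ that commutes with an element of $\Omega$ acts trivially on $\fk_\ell$.
\end{prop}

\begin{proof}
Let $N$ be the stabilizer of $P_0$ in $\Aut(\fg)$, and let $W=(\Lie N)^\perp$. Then $\fh^\perp$ is the sum of $W$ and a subspace centralizing $\fh$. So $H$ has finite generic stabilizer on $W$. The real points of $W$ for a compact form of $H$ are Zariski dense and have closed orbits. The stable locus $W^{s}$ is therefore non-empty. It is $N$-invariant, and the action map $H\times W^s\to W^s\times W^s$ is finite \cite[Corollary~2.5]{MFK94}. These properties persist over $\Z_\ell$ for large $\ell$.

Choose boundedly many $n_j\in N(\Z_\ell)$ with $\CF_\ell\subset\bigcup n_jH(\Q_\ell)$, and choose $\bar Y\in W^s(\F_\ell)$. The set $\Xi$ of elements of $\bigcup\bar n_jH(\F_\ell)$ fixing $\bar Y$ has bounded size. A non-trivial automorphism of $\fk_{\F_\ell}$ fixes a proper subvariety of bounded degree of the variety of Borel subalgebras. By the Lang--Weil estimates, there is a Borel subalgebra $\mathfrak b\subset\fk_{\F_\ell}$ such that each element of $\Xi$ preserving $\mathfrak b$ is trivial on $\fk_{\F_\ell}$.

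Lift $\mathfrak b$ and a maximal torus to $\Z_\ell$, and let $\lambda:\mathbb G_m\to H_{\Z_\ell}$ be the sum of the positive coroots. Its weights on $\fg$ have absolute value less than a constant $a$. The vectors
$$Y'=\ell^a\lambda(\ell)Y,\qquad Y\in W(\Z_\ell),\quad Y\equiv\bar Y\pmod\ell,$$
lie in $\ell W(\Z_\ell)$ and include a full residue class modulo $\ell^{2a}$. The map $Y'\mapsto e^{\ad Y'}P_0e^{-\ad Y'}$ is an $N(\Z_\ell)$-equivariant isometry from $\ell W(\Z_\ell)$ onto the residue disc of $P_0$. Let $\Omega$ be the image of that class, so $k=2a$.

If $F\in\CF_\ell$ commutes with an element of $\Omega$, it fixes the corresponding $Y'$. Then $F_1=\lambda(\ell)^{-1}F\lambda(\ell)$ fixes $Y$. Write $F_1=n_ju$ with $u\in H(\Q_\ell)$. Both $Y$ and $uY=n_j^{-1}Y$ lie in $W^s(\Z_\ell)$, so finiteness of the action map gives $u\in H(\Z_\ell)$. Hence $F_1$ is integral and $\bar F_1\in\Xi$. Moreover $F_1$ has finite order, because some power of it lies in the stabilizer of $Y$ in $H$.

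Conjugation by $\lambda(\ell)$ multiplies the component of $F_1$ from weight $j$ to weight $i$ by $\ell^{i-j}$. Since $F$ is integral, this component vanishes modulo $\ell$ for $i<j$. Thus $\bar F_1$ preserves $\mathfrak b$ and is trivial on $\fk_{\F_\ell}$. Having finite order, $F_1$ is trivial on $\fk_\ell$, and so is $F$.
\end{proof}

\subsection{Relations above one place of $\Q$}
For a large prime $q\nmid\Delta(s)$ and a transport $\theta$ at level $q$, put
$$t(\theta)=\tr(P_0\,\theta P_s\theta^{-1})\in\F_q.$$
This trace replaces the polynomial relations of the G-functions method. The next lemma plays the role of their non-triviality.

\begin{lemma}\label{lem:trace}
Let $q$ be large, $P\in\CO(\F_q)$, and $J$ a simple factor of $G(\F_q)^+$. For all $g\in G(\F_q)$ outside a proportion $O(1/q)$, the function $j\mapsto\tr(P_0\,jgP(jg)^{-1})$ takes each value on a proportion $O(1/q)$ of $J$.
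\end{lemma}

\begin{proof}
By homogeneity of $\CO$, spreading out, and the Lang--Weil estimates, it suffices to show that $j\mapsto\tr(P_0\,jP_0j^{-1})$ is non-constant on each simple factor of $G_\CC$. On a compact form of $G_\CC$ compatible with $\fh$, this function equals $\dim\fh$ only where $j$ normalizes $\fh$. If it were constant, a simple ideal $\mathfrak j$ would normalize $\fh_\CC$. Then either $\mathfrak j\subset\fh_\CC$, or $\fh_\CC$ projects to zero in $\mathfrak j$.

In the first case $\mathfrak j$ commutes with $\fh^\perp$, contrary to smallness. In the second, $\fh$ projects to zero in a $\Q$-simple factor of $\fg$. This is impossible, because the Hodge cocharacter is non-trivial in each such factor.
\end{proof}

In particular, $t$ takes each value on a proportion $O(1/q)$ of the transports.

\begin{prop}\label{prop:oneplace}
Fix $a>0$. For all but finitely many $s\in\mathcal S$ and every place $v$ of $\Q$, the places above $v$ at which $s$ is close to $s_0$ have weight at most $h/\Lambda^a$.
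\end{prop}

\begin{proof}
Choose a moderate prime $q>\Lambda^{a+2}$ not dividing $\Delta(s)$. Outside a set of moderate weight, $\theta_w$ is defined at level $q$. By Proposition~\ref{prop:runge}(2), the places with a given value of $t(\theta_w)$ have weight $O(h/q)$. By \eqref{eq:equivariance}, $t(\theta_w)$ is constant on $G_{K(s)}$-orbits of places. There are $O(d)$ such orbits above $v$, so the total weight is $O(dh/q)$.
\end{proof}

\subsection{Relations between conjugate points}

\begin{prop}\label{prop:pair}
Let $\CW$ be a set of good places at which $s$ is close to $s_0$, with $h/\wt(\CW)$ moderate. For all but finitely many $s$, there are $w\in\CW$, a Frobenius element $\sigma$ at $w$ and an admissible $\iota$ such that $\iota^{-1}\sigma$ commutes with $\theta_wP_s\theta_w^{-1}$ on $\fg_{s_0,\ell}$, for every prime $\ell$ with $w\nmid\ell$.
\end{prop}

\begin{proof}
There are $O(d)$ possibilities for $(\sigma|_K,\sigma s)$. Shrinking $\CW$, with $h/\wt(\CW)$ still moderate, we may assume that one of them is realized by a Frobenius element at each $w\in\CW$. Denote the corresponding conjugate objects by primes. Then $|x'(s')|_w=|x(s)|_w$, and \eqref{eq:equivariance} gives
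\begin{equation}\label{eq:relation}
t(\theta_w)=t'(\theta'_w)
\end{equation}
at each large prime level $q\nmid\Delta(s)$ with $w\nmid q$. Whenever we choose such a $q$, we remove the places above it, as Proposition~\ref{prop:oneplace} allows.

\emph{Step 1: a correspondence.} Take a moderate $q$ with $\sqrt q$ much larger than $h/\wt(\CW)$. By Lemma~\ref{lem:trace}, a proportion $O(1/q)$ of the pairs of transports satisfy \eqref{eq:relation}. Proposition~\ref{prop:runge}(3), applied to $C_q$ and $C'_q$, gives $R(x(s),x'(s'))=0$ with $R$ of moderate degree and height.

We may take $R$ irreducible. It involves both variables, since $h$ is not moderate. Let $\Gamma$ be the normalization of a component through $(s,s')$ of the curve $R(x,x')=0$ in $C\times C'$, and let $Q\in\Gamma$ lie above $(s,s')$. The complexity of this component and its degrees over $C$ and $C'$ are moderate. Let $\Theta$ be the monodromy group of $\fg\oplus\fg'$ on $\Gamma$.

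\emph{Step 2: the characters of $\Theta$ on $\fg$ and $\fg'$ are equal.} Fix a semialgebraic triangulation of $C(\CC)\times C'(\CC)$. By \cite[Theorem~5.43]{BPR06}, the smooth locus of the image of $\Gamma$ has a compatible triangulation with a moderate number of simplices. So $\Theta$ is generated by products of moderately many fixed transition matrices.

Suppose that the characters differ. The algebra spanned by $\Theta$ is spanned by words of bounded length in these generators. So on some element the characters differ by a non-zero integer $m$ with $\log|m|$ moderate. Choose a new moderate prime $q\nmid m\Delta(s)$, much larger than $h/\wt(\CW)$ and than the degrees of $\Gamma$.

Let $\Theta_q\subset G(\F_q)\times G'(\F_q)$ be the reduction of $\Theta$. Its projections have index less than $q$ in the monodromy groups of $C$ and $C'$, so they contain $G(\F_q)^+$ and $G'(\F_q)^+$. If both projections were injective, $\Theta_q$ would be the graph of an isomorphism. By the description of isomorphisms of finite simple groups of Lie type \cite{Ste68}, it would be induced by an $\F_q$-linear isomorphism $\fg_{\F_q}\to\fg'_{\F_q}$. This would give $q\mid m$. Hence $\Theta_q$ contains $J\times1$ or $1\times J'$ for a simple factor $J$ or $J'$. By Lemma~\ref{lem:trace}, in each coset of $\Theta_q$ only a proportion $O(1/q)$ of the pairs of transports satisfy \eqref{eq:relation}.

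Let $\CX$ be the component through $(Q,\tilde s,\tilde s')$ of the pullback of $C_q\times C_q'$ to $\Gamma$. It has moderate complexity; let $\mu$ be the degree of $x$ on it. At the places of $\CW$, outside a set of moderate weight, our point is close to some zero $b$ of $x$. For a coordinate $z$ of $C\times C'$, we have $|z(Q)-z(s_0,s_0')|_w\le|x(s)|_w$. By \eqref{eq:close} applied to $1/z$, the function $z$ has no pole at $b$. By \eqref{eq:close} applied to $z$,
$$|z(b)-z(s_0,s_0')|_w\le\rho_w^2|x(s)|_w^{1/\mu}.$$
The difference on the left has moderate height. After removing another set of moderate weight, it follows that $b$ lies above $(s_0,s_0')$.

By \eqref{eq:close}, the disc around $b$ then maps into the residue disc of $(s_0,s_0')$. So $(\theta_w,\theta_w')$ is the pair of transports given by $b$, and it satisfies \eqref{eq:relation}. Above a given point of $\Gamma$, all zeros of $x$ have the same multiplicity. Proposition~\ref{prop:runge}(2) therefore gives $\wt(\CW)=O(h/q)$, a contradiction.

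\emph{Step 3: conclusion.} The representations $\fg$ and $\fg'$ of $\Theta$ are semisimple with the same character, hence isomorphic. They therefore have the same kernel in the Zariski closure of $\Theta$. The Lie algebra of this closure is thus the graph of a flat isomorphism $\iota:\fg\to\fg'$ on $\Gamma$.

Apply the argument just given for $\CX$ to $\Gamma$ itself. We find $w\in\CW$ and a $w$-adic disc mapping to $\Gamma$, passing through $Q$ and centered at a point $b$ above $(s_0,s_0')$, whose image lies in the residue disc of $(s_0,s_0')$. Here $Q$ may be replaced by another point above $(s,s')$. Both Tate modules are constant on this disc, so $\theta_w'\iota_Q=\iota_b\theta_w$. Let $\sigma$ be our Frobenius element at $w$. By \eqref{eq:equivariance},
$$(\iota_b^{-1}\sigma)\,\theta_w=\theta_w\,(\iota_Q^{-1}\sigma).$$
Both $\iota_Q$ and $\sigma$ carry $P_s$ to $P_{s'}$, and $\iota_b$ is admissible. This proves the proposition.
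\end{proof}

\subsection{The contradiction}
Take $\ell$ from Lemma~\ref{lem:center} and $\Omega$ from Proposition~\ref{prop:class}. The residue disc of $P_0$ lies in its $\widetilde G(\Z_\ell)$-orbit. By strong approximation, there is a transport $\theta$ at level $\ell^k$ that carries $P_s$ into $\Omega$.

The curve $C_{\ell^k}$ has moderate complexity. By the lower bound in Proposition~\ref{prop:runge}(2), the set $\CW$ of places with $\theta_w=\theta$ has $h/\wt(\CW)$ moderate. By Proposition~\ref{prop:oneplace}, this remains true after removing the places that are not good, those above $\ell$, and those above the primes excluded in Lemma~\ref{lem:frob}.

Proposition~\ref{prop:pair} now gives $w\in\CW$ and an element $\iota^{-1}\sigma\in\CF_\ell$, with $\sigma$ a Frobenius element at $w$, that commutes with $\theta_wP_s\theta_w^{-1}\in\Omega$. By Proposition~\ref{prop:class}, it acts trivially on $\fk_\ell$. This contradicts Lemma~\ref{lem:frob}. \qed

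\section{Height bounds and applications}

\subsection{Fibers with a CM factor}
The next bound completes the proof of Theorem~\ref{thm:height}. Like \cite{HP12}, it compares heights attached to bundles of different positivity. For abelian surfaces, the resulting finiteness statement is the $E\times\mathrm{CM}$ theorem of \cite{OAI26a}.

\begin{prop}\label{prop:cm}
Assume that $C$ has dense monodromy. If $A_s$ has a non-zero CM abelian subvariety, then $h\ll d$.
\end{prop}

\begin{proof}
After a finite cover, $A$ extends to a semi-abelian scheme over a proper integral model of the completion $\bar C$, by Gabber's lemma \cite{Del85}. Let $\omega$ be its Hodge bundle on $\bar C$. It is nef, and is the sum of an ample bundle $\omega^+$ and a unitary flat bundle \cite{Kol87,CD14}. Here $\omega^+$ is the part of $\omega$ in the sum $V^+$ of the non-unitary constituents of $H^1(A_s,\CC)$. As a step of the Harder--Narasimhan filtration, it is defined over $\Qb$.

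Let $B$ be the largest CM abelian subvariety of $A_s$, and $r=\dim B$. No constituent of $H^1$ has finite monodromy, so the Galois conjugates of $V^+$ span $H^1(A_s,\CC)$. Hence restriction to $B$ is non-zero on $V^+$, and so, by Hodge symmetry, on $\omega_s^+$. The fiber of the ample bundle $\omega^+\otimes\bigwedge^{r-1}\omega$ at $s$ therefore surjects onto $\det\omega_B$.

Let $\mathcal L$ be an ample line bundle defining $h$. For some fixed $m$, the bundle $\mathrm{Sym}^m(\omega^+\otimes\bigwedge^{r-1}\omega)\otimes\mathcal L^{-1}$ is generated by finitely many sections. One of them has non-zero image in $(\det\omega_B)^m\otimes\mathcal L_s^{-1}$.

By functoriality of N\'eron models, this image is integral up to a fixed denominator. At an archimedean place, the Faltings norm on $\det\omega_B$ is a constant times $(\deg B)^{1/2}$ times the quotient Hodge norm. The Hodge metric has logarithmic singularities on $\bar C$. Taking arithmetic degrees gives
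$$h\le m\,h_F(B)+O(\log\deg B+\log h).$$

The subvariety $B$ is cut out by a central idempotent, whose denominator divides $\disc\End A_s$. So $\deg B\ll(dh)^c$ by \cite{MW94}, and the CM fields of the simple factors of $B$ have discriminants $\ll(dh)^c$. Over $K(s)$, the variety $B$ is isogenous to a product $B'$ of simple varieties with CM by maximal orders. By \cite[Corollary~3.3]{Tsi18}, the Faltings height of such a simple variety is $O_\epsilon(D^\epsilon)$, where $D$ is the absolute discriminant of its CM field. Thus $h_F(B')\ll(dh)^{1/2}$. The isogeny estimate \cite{GR14} gives the same bound for $h_F(B)$, and $h\ll d$ follows.
\end{proof}

\subsection{From height bounds to finiteness}
This step follows \cite{HP12}. Proposition~\ref{prop:disc} allows us to use the projectors $P_s$ as parameters.

\begin{prop}\label{prop:count}
Let $C$ be Hodge generic, and fix $c_1,c_2$. Only finitely many $s\in C(\Qb)$ with $h\le c_1d^{c_2}$ lie on special subvarieties of codimension at least two.
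\end{prop}

\begin{proof}
Suppose that there are infinitely many. By Northcott's theorem their degrees are unbounded. The conjugates of such a point over $K$ have the same properties, and by Proposition~\ref{prop:disc} their projectors have multiplicative height $\ll d^c$.

Let $\check X=\check X_1\times\check X_2$ be the compact dual, decomposed according to $G=G_1\times G_2$. The period map $\varphi$ takes values in $\check Y=\{x_1\}\times\check X_2$. Its image is Zariski dense there, because it is $\Pi$-stable.

There are a chart $U$ and a $G(\CC)$-orbit $\mathcal I\subset\End(\fg_\CC)\times\check X$ such that, for infinitely many $s$, we have $u\in U$ and $(P_u,\varphi(u))\in\mathcal I$ for $\gg d$ conjugates $u$ of $s$. The fiber of $\mathcal I$ above a projector is a finite union of translates of the compact dual of a special subvariety of codimension at least two. Each of these is homogeneous over $\check X_1$, since $x_1$ is Hodge generic. So the fiber meets $\check Y$ in codimension at least two.

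The set $\{(P,u)\in\End(\fg_\R)\times U:(P,\varphi(u))\in\mathcal I\}$ is definable in $\R_{\mathrm{an},\exp}$ \cite{BKT20}. It has points with $\gg d$ distinct second coordinates whose first coordinates are rational of height $\ll d^c$. By \cite[Corollary~7.2]{HP16}, for large $d$ it contains a continuous path with semialgebraic first coordinate and non-constant second coordinate.

The first coordinate lies on a complex algebraic set of dimension at most one. The union of the fibers of $\mathcal I$ above this set meets $\check Y$ inside a proper subvariety. That subvariety contains $\varphi(u)$ for uncountably many $u$, and hence the whole period image. This is a contradiction.
\end{proof}

\subsection{Small groups}
For a simple ideal $\mathfrak s$ of $\fh_\CC^{\der}$, let $\kappa(\mathfrak s)$ be the ratio of the restricted Killing form of $\fg$ to the Killing form of $\mathfrak s$. The following is the criterion of Andreev, Vinberg and \`Elashvili \cite{AVE67}.

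\begin{lemma}\label{lem:ave}
If $\kappa(\mathfrak s)>2$ for every $\mathfrak s$, then $H$ is small.
\end{lemma}

\begin{proof}
Pass to compatible compact forms. A principal isotropy algebra $\fm$ of $\fh$ on $\fh^\perp$ acts trivially on the normal space to its orbit. So, as an $\fm$-module, $\fh^\perp$ is the sum of $\fh/\fm$ and a trivial module. For $Y\in\fm$ this gives $|\tr_\fg(\ad Y)^2|\le2|\tr_\fh(\ad Y)^2|$. The opposite strict inequality holds for non-zero elements of each simple ideal and of the center, and these are mutually orthogonal. So $\fm=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
If $s$ lies on one of the subvarieties in question, then $H_s$ has small image in the same quotient of $G$. Theorem~\ref{thm:height}, applied to the image of $C$ in the corresponding Shimura variety, gives $h\ll d^c$. There are finitely many quotients, so Proposition~\ref{prop:count} gives the first assertion.

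If the group of $Z$ is $\Q$-simple and semisimple, the ideals $\mathfrak s$ are Galois conjugate and share the same $\kappa(\mathfrak s)$. The two Killing forms take the values $2\dim S$ and $2\dim Z$ on the Hodge cocharacter. So $\kappa(\mathfrak s)=\dim S/\dim Z$, and Lemma~\ref{lem:ave} applies.
\end{proof}

\subsection{Special curves}

\begin{lemma}\label{lem:cases}
Let $G$ satisfy the assumption of Theorem~\ref{thm:curves} on its real factors, and let $s$ be a point lying on a special subvariety of dimension at most one. Then one of the following holds:
\begin{enumerate}
\item $H_s$ is small;
\item $A_s$ has a non-zero CM abelian subvariety;
\item $\dim S\le2$ and $H_s$ is a $\Q$-simple adjoint group.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\fk=\fh_s^{\der}$ kills a non-zero vector of $V_\CC$, then $V^\fk$ is a non-zero Hodge substructure with commutative Mumford--Tate group, and (2) holds. Assume that it does not. Then $\fk$ has non-zero projection to every simple ideal of $\fg_\CC$. It is $\Q$-simple of type $A_1$, with exactly one non-compact real factor.

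Assume also that (1) fails. By Lemma~\ref{lem:ave} and Galois conjugation, $\kappa(\mathfrak s)\le2$ for every factor $\mathfrak s\simeq\mathfrak{sl}_2$ of $\fk_\CC$. Now $2\kappa(\mathfrak s)=\sum_jh_j^\vee i_j$, where $j$ runs over the simple ideals of $\fg_\CC$, $h_j^\vee$ is the dual Coxeter number, and $i_j$ is the Dynkin index of the projection of $\mathfrak s$. This leaves two possibilities.

In the first, each $\mathfrak s$ projects non-trivially to at most two ideals, all of type $A_1$. Then every ideal is the isomorphic image of exactly one $\mathfrak s$. So $\fk$ has trivial centralizer in $G$, and $\fg_\R$ has at most two non-compact factors. This is (3).

In the second, each $\mathfrak s$ is a long root subalgebra of an ideal of type $A_2$, $C_2$, $C_3$ or $A_3$. In the standard representation it acts on a plane and kills a complement. Consider the ideal containing the non-compact $\mathfrak s$. By assumption, its standard representation is the direct sum of the planes of the factors $\mathfrak s$ that it contains.

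This is impossible in type $A_2$. In types $C_2$ and $C_3$, the real ideal is split and the planes are real, so there would be at least two non-compact $\mathfrak s$. In type $A_3$, there are two planes, one of signature $(1,1)$ and one definite. So the real factor is $\mathrm{PU}(3,1)$. By the assumption on $G$, the exterior square occurs in $V_\CC$, and $\fk$ kills the determinant of either plane. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Up to finite covers, write $S=S_1\times S_2$ and $C=\{x_1\}\times C_2$, where $C_2$ has dense monodromy and $S_1$ may be a point. We may assume that $C$ meets a special curve. Since $x_1$ is Hodge generic, $\dim S_1\le1$, and so $\dim S_2\ge2$.

Let $s=(x_1,s_2)\in C$ lie on a special curve. It is algebraic, being an isolated intersection point of two curves over $\Qb$. Apply Lemma~\ref{lem:cases} to $s_2\in S_2$. In cases (1) and (2), Theorem~\ref{thm:height} and Proposition~\ref{prop:cm} for $C_2$ give $h\ll d^c$. By Proposition~\ref{prop:count} for $C$, there are finitely many such $s$.

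In case (3), $\dim S_2=2$ and $\dim S_1=1$. Both $G_1$ and $H_{s_2}$ are then identified with $H_s^{\mathrm{ad}}$, compatibly with Hodge structures. So all these points $s_2$ are images of $x_1$ under homomorphisms $G_1\to G_2$, and they lie in a single generalized Hecke orbit. By the Andr\'e--Pink--Zannier theorem of Richard and Yafaev \cite{RY25}, a curve in a Shimura variety of abelian type with infinitely many points in such an orbit is weakly special. But $C_2$ is not, since it has dense monodromy and $\dim S_2=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threefolds}]
A Shimura variety of dimension at most three has simple factors of types $A_1$, $A_2$, $A_3$ and $C_2$ only, so it is of abelian type. By \cite{GZP26}, the conjecture for a subvariety reduces to the conjecture for those of its projections to products of simple factors that are defined over $\Qb$. We may therefore work over $\Qb$.

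For surfaces, and for curves contained in a Shimura variety or special subvariety of dimension at most two, the conjecture follows from the Andr\'e--Oort theorem \cite{Tsi18,PST21}. A Hodge generic curve in a threefold contains finitely many special points by the same theorem. It has finitely many points on special curves by Theorem~\ref{thm:curves}.
\end{proof}

\end{document}
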